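\documentclass[a4paper,12pt]{article}
\usepackage{amssymb,amsmath}
\newtheorem{The}{Theorem}[section]
\newtheorem{Lem}[The]{Lemma}
\newtheorem{Prop}[The]{Proposition}
\newtheorem{Cor}[The]{Corollary}
\newtheorem{Rem}[The]{Remark}
\newtheorem{Prob}[The]{Problem}
\newtheorem{Def}[The]{Definition}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\MA}{\mathrm{MA}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\pf}{\noindent{\it Proof.} }
\newcommand{\fin}{\hfill$\Box$\par\vspace{2ex}}

\begin{document}

\begin{center}
{\Large\bf Fekete Points in Transcendental Cohomology Classes}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\vspace{1ex}

\noindent{\small{\bf Abstract.} Fekete points, the transfinite diameter and Berman's random point processes are defined through the determinant of a basis of sections of a line bundle. Their limits make sense in every big $(1,1)$-class of a compact K\"ahler manifold $X$, but the determinant does not. We replace it by an extremal quasi-plurisubharmonic function on $X^N$ with prescribed Lelong numbers along the diagonals. We prove that the largest attainable Lelong numbers compute the volume of the class as $N\to+\infty$. The lower bound comes from a minimum principle on the space of K\"ahler potentials, the upper bound from an exclusion principle for maximising configurations. Two applications follow. The transfinite diameter formula of Berman and Boucksom and the equidistribution theorem of Berman, Boucksom and Witt Nystr\"om hold in every big class. The solutions of the Calabi--Yau and Aubin--Yau equations are obtained from random points in every K\"ahler class, whether or not $X$ is projective.}

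\section{Introduction}

Let $X$ be a connected compact K\"ahler manifold of dimension $n\geq1$. Let $\theta$ be a smooth closed real $(1,1)$-form on $X$ and let $\alpha\in H^{1,1}(X,\R)$ be its class. We write $dd^c=\frac{i}{2\pi}\partial\bar\partial$ and normalise Lelong numbers so that $\log|z|^2$ has Lelong number $1$ at the origin.

If $\alpha$ is big, it has a positive volume $\vol(\alpha)$ [Bou02]. Its $\theta$-plurisubharmonic ($\theta$-psh) functions $\varphi$ with minimal singularities have a Monge--Amp\`ere probability measure $\MA(\varphi)$ and an energy $\cE(\varphi)$ [BEGZ10], recalled in \S\ref{sec:prelim}. For a non-pluripolar compact set $K\subset X$ and a weight $u\in C^0(X)$, the {\it equilibrium potential} and the {\it equilibrium measure} are
$$P_Ku:=\big(\sup\{\psi\ \theta\mbox{-psh}\ ;\ \psi\leq u\mbox{ on }K\}\big)^{\star},\qquad \mu_{K,u}:=\MA(P_Ku),$$
where the star denotes upper semicontinuous regularisation.

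None of this requires $\alpha$ to be rational. Classical potential theory has a second half, in which capacities and equilibrium measures arise from finite configurations of repelling points. In dimension $n\geq2$ that half has been developed for first Chern classes of line bundles. The purpose of this paper is to solve the following problem.

\begin{Prob}\label{Prob:main} Let $\alpha$ be an arbitrary big class. Attach to $\theta$ a plurisubharmonic interaction between $N$ points of $X$ from which the volume of $\alpha$, the equilibrium energies and measures and, when $\alpha$ is K\"ahler, the Calabi--Yau metrics in $\alpha$ are recovered as $N\to+\infty$.
\end{Prob}

We first recall the solution for line bundles.

\subsection{The setting of line bundles}\label{subsec:setting}

Let $\theta_N$ be the sum of the pull-backs of $\theta$ under the projections $X^N\to X$. For $x\in X^N$ put $\delta(x):=\frac1N\sum_i\delta_{x_i}$. Given a $\theta_N$-psh function $\Psi_N$ with $\sup\Psi_N=0$, set
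\begin{equation}\label{eqn:FN}
F_N(K,u):=\frac1N\max_{x\in K^N}\Big(\Psi_N(x)-\sum_{i=1}^Nu(x_i)\Big).
\end{equation}
The maximisers are the {\it Fekete configurations} of $(K,u)$. The limit of $F_N(K,u)$, if it exists, is the logarithm of the {\it transfinite diameter}.

Suppose that $\theta$ is the curvature form of a Hermitian metric on a big line bundle $L$. One then takes $N=h^0(X,L^k)$, a suitably scaled basis $(s_j)$ of $H^0(X,L^k)$ and
\begin{equation}\label{eqn:slater}
\Psi_N(x)=\frac1k\log\big|\det\big(s_j(x_i)\big)\big|^2.
\end{equation}

\subsection{Results of Berman, Boucksom and Witt Nystr\"om}

In this setting $n!\,N/k^n$ tends to $\vol(\alpha)$ by [Bou02]. Berman and Boucksom [BB10] proved that $F_N(K,u)$ tends to $-\cE(P_Ku)$. With Witt Nystr\"om they deduced in [BBW11] that Fekete configurations equidistribute towards $\mu_{K,u}$. For $L$ ample, Berman [Ber17] proved that the Gibbs measures of (\ref{eqn:slater}) at positive temperature produce the solution of the Aubin--Yau equation. He also proposed a formula for the solution of the Calabi--Yau equation at infinite temperature [Ber17, \S6.1].

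Later extensions, such as the one to singular metrics in [DX24], still rest on spaces of sections. For transcendental classes there are substitutes for the Bergman kernel based on Monge--Amp\`ere equations [Ber19], and the volume function is now well understood thanks to Tosatti's proof of the transcendental Morse inequality [Tos26]. These results do not involve configurations of points. We know of no earlier replacement for (\ref{eqn:slater}) even on a general K3 surface, which carries no non-trivial line bundle.

\subsection{Results proved in this paper}

We keep one feature of the determinant, namely its vanishing when several points collide. For $I\subset\{1,\dots,N\}$ let $\Delta_I\subset X^N$ be the set where the $x_i$, $i\in I$, all coincide. Let $\nu(\Psi,\Delta_I)$ be the infimum of the Lelong numbers of $\Psi$ at the points of $\Delta_I$. Put
$$\ell(M):=\frac{n}{n+1}\big(M^{1+\frac1n}-M\big).$$

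\begin{Def}\label{Def:main} Let $\alpha$ be pseudoeffective and $N\geq2$. For $\gamma\geq0$, let $\cS_N(\theta,\gamma)$ be the set of symmetric $\theta_N$-psh functions $\Psi$ on $X^N$ such that $\sup\Psi=0$ and
$$\nu(\Psi,\Delta_I)\geq\gamma\,\ell(|I|)\qquad\mbox{for all } I.$$
We denote by $\gamma_N(\alpha)$ the largest $\gamma$ for which this set is non-empty, and by $\Psi_N^{\theta}$ the largest element of $\cS_N(\theta,\gamma_N(\alpha))$.
\end{Def}

Both exist by compactness (see \S\ref{subsec:basic}), and $\gamma_N(\alpha)$ depends only on $\alpha$. On $\mathbb{P}^1$ with the Fubini--Study form of area one, $\ell(M)=\binom M2$, $\gamma_N=1/(N-1)$ and $\Psi_N^\theta$ is the function (\ref{eqn:slater}) given by the Vandermonde determinant. Our main result is the following.

\begin{The}\label{The:vol} For every pseudoeffective class $\alpha$ on a compact K\"ahler manifold of dimension $n$,
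$$\lim_{N\to+\infty}N\,\gamma_N(\alpha)^n=\vol(\alpha).$$
\end{The}

The two applications below complete the solution of Problem \ref{Prob:main}. In both, $\Psi_N=\Psi_N^\theta$. More general statements are given in Theorems \ref{The:Fekete} and \ref{The:random}.

\begin{The}\label{The:introFekete} Let $\alpha$ be big, let $K\subset X$ be compact and non-pluripolar, and let $u\in C^0(X)$. Then $F_N(K,u)\to-\cE(P_Ku)$. Moreover $\delta(x^N)\to\mu_{K,u}$ weakly for every sequence of Fekete configurations $x^N$ of $(K,u)$.
\end{The}

\begin{The}\label{The:introRandom} Let $\theta=\omega$ be a K\"ahler form of volume $V=\int_X\omega^n$ and let $\mu$ be a smooth positive volume form of mass one.

\noindent $(a)$ The functions
$$\varphi_N(x):=\int_{X^{N-1}}\Psi_N(x,\cdot)\,d\mu^{\otimes(N-1)}-\int_{X^N}\Psi_N\,d\mu^{\otimes N}$$
converge in $L^1(X)$ to the K\"ahler potential $\varphi_0$ with $(\omega+dd^c\varphi_0)^n=V\mu$ and $\int\varphi_0\,d\mu=0$.

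\noindent $(b)$ Fix $\beta>0$ and draw $x\in X^N$ from the probability measure proportional to $e^{\beta\Psi_N}\mu^{\otimes N}$. Then $\delta(x)$ converges in probability to $e^{\beta\varphi_\beta}\mu$, where $\varphi_\beta$ is the K\"ahler potential with $(\omega+dd^c\varphi_\beta)^n=Ve^{\beta\varphi_\beta}\mu$.
\end{The}

The potentials $\varphi_0$ and $\varphi_\beta$ exist by [Yau78] and [Aub78]. If $K_X$ is trivial and $\mu$ is the canonical volume form, $(a)$ gives the Ricci-flat metric of an arbitrary K\"ahler class.

The main difficulty is to produce elements of $\cS_N(\theta,\gamma)$ with $N\gamma^n$ close to the volume without any holomorphic sections. We do this in \S\ref{sec:construction}. The function we build is a renormalised energy of $N$ point masses. It is an infimum over all K\"ahler potentials, and we show that this infimum is quasi-psh in the positions of the points. The model for that statement is Kiselman's minimum principle [Kis78].

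In \S\ref{sec:exclusion} we show that poles along the diagonals force a sharp upper bound on the density of a maximising configuration. In the complex plane, bounds of this type are the incompressibility estimates of Lieb, Rougerie and Yngvason [LRY19], proved by electrostatic screening. We use a dilation argument, which works in all dimensions. When $N\gamma^n$ tends to the volume, the bound leaves room for only one limit measure. Random points are treated in \S\ref{sec:random}.

For $n\geq2$ the Lelong numbers of Definition \ref{Def:main} match those of a determinant only to leading order in $|I|$ (see Remark \ref{Rem:slater}). Nothing more is needed here, and we do not claim that the exact vanishing orders of a determinant can be reached in a transcendental class.

\section{Preliminaries}\label{sec:prelim}

This section lists the known results that we use. A general reference is [GZ17].

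\subsection{Lelong numbers and volumes}\label{subsec:basic}

The $\theta_N$-psh functions with supremum $0$ form a compact subset of $L^1(X^N)$. On this set the Lelong numbers are uniformly bounded, and they are upper semicontinuous in both the function and the point. So the sets $\cS_N(\theta,\gamma)$ are compact and $\gamma_N(\alpha)$ is finite and attained. These sets are also stable under finite maxima. By Choquet's lemma, each non-empty one has a largest element.

By [Bou02], the volume is continuous on the pseudoeffective cone and is positive exactly on big classes. If $\alpha$ is big and $v<\vol(\alpha)$, then [Bou02, Theorem 1.4] gives a modification $\pi:\widetilde X\to X$, a K\"ahler form $\widetilde\omega$ and an effective $\R$-divisor $Z$ on $\widetilde X$ such that
\begin{equation}\label{eqn:fujita}
\pi^\star\alpha=\{\widetilde\omega\}+\{Z\},\qquad\int_{\widetilde X}\widetilde\omega^n>v.
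\end{equation}

\subsection{Energy and envelopes in a big class}

Let $\alpha$ be big and write $\theta_\varphi:=\theta+dd^c\varphi$. Products of currents are non-pluripolar products. For $\theta$-psh functions with minimal singularities one sets $\MA(\varphi):=\theta_\varphi^n/\vol(\alpha)$. The energy is characterised by $\cE(P_X0)=0$ and
\begin{equation}\label{eqn:cocycle}
\cE(\varphi)-\cE(\psi)=\frac1{(n+1)\vol(\alpha)}\sum_{j=0}^n\int_X(\varphi-\psi)\,\theta_\varphi^j\wedge\theta_\psi^{n-j}.
\end{equation}
It is non-decreasing and satisfies
\begin{equation}\label{eqn:concave}
\cE(\varphi)\leq\cE(\psi)+\int_X(\varphi-\psi)\,\MA(\psi).
\end{equation}
Both $\cE$ and $\MA$ are continuous along monotone sequences within this class of functions (see [BEGZ10] and [BBGZ13, \S\S1--2]). The functions $P_Ku$ have minimal singularities. For {\it smooth} $u$, Di Nezza and Trapani [DT21] proved that
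\begin{equation}\label{eqn:DT}
\vol(\alpha)\,\mu_{X,u}={\bf 1}_{\{P_Xu=u\}}\,\theta_u^n.
\end{equation}

Part $(ii)$ of the next lemma is the differentiability theorem of [BB10]. We include a short proof for an arbitrary big class.

\begin{Lem}\label{Lem:diff} Let $K$ be compact and non-pluripolar.

\noindent $(i)$ Let $\chi\geq0$ be smooth with zero set $K$, and let smooth functions $u_j$ increase uniformly to $u$. Then $P_X(u_j+j\chi)$ increases almost everywhere to $P_Ku$.

\noindent $(ii)$ For every $C^1$ path $(u_t)$ in $C^0(X)$ we have $\frac{d}{dt}\cE(P_Ku_t)=\int\dot u_t\,d\mu_{K,u_t}$.
\end{Lem}

\pf The functions in $(i)$ are $\leq P_Ku$. Let $\psi$ be $\theta$-psh with $\psi\leq u$ on $K$, and let $\varepsilon>0$. Then $\psi<u+\varepsilon$ near $K$, so $\psi-2\varepsilon\leq u_j+j\chi$ on $X$ for $j$ large. This proves $(i)$.

For $K=X$ and smooth $u,w$, (\ref{eqn:concave}) and (\ref{eqn:DT}) give
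$$\int(w-u)\,d\mu_{K,w}\leq\cE(P_Kw)-\cE(P_Ku)\leq\int(w-u)\,d\mu_{K,u}.$$
By $(i)$, these inequalities extend to any $K$ and to continuous $u,w$. The potentials $P_Kw$ and $P_Ku$ differ by at most $\sup|w-u|$. Hence $\mu_{K,w}\to\mu_{K,u}$ weakly when $w\to u$ uniformly, and $(ii)$ follows. \fin

\subsection{Discs of K\"ahler potentials}\label{subsec:discs}

Let $\omega$ be a K\"ahler form of volume $V$, and put $E:=V\cE$. Let $\cH$ be the set of smooth $\varphi$ with $\omega_\varphi>0$ and let $\cH_-:=\{\varphi\in\cH\,;\,\varphi\leq0\}$. Every $\omega$-psh function is a decreasing limit of elements of $\cH$ ([Dem92], [BK07]).

Let $\D$ be the unit disc and let $(\varphi_t)_{t\in\partial\D}$ be a smooth family in $\cH$. For every small $\varepsilon>0$ there is $\Phi\in C^\infty(\overline\D\times X)$ such that
\begin{equation}\label{eqn:dirichlet}
\omega+dd^c\Phi>0,\qquad(\omega+dd^c\Phi)^{n+1}=\varepsilon\,\omega^n\wedge dd^c|t|^2,\qquad\Phi_t=\varphi_t\ \mbox{ for }t\in\partial\D.
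\end{equation}
Here $\Phi_t:=\Phi(t,\cdot)$, and $\omega$ also denotes its pull-back. Indeed, this Dirichlet problem is solvable as soon as it has a smooth subsolution ([Che00], [Bou12, Theorem A]). One such subsolution is $\kappa(|t|)\varphi_{t/|t|}+C(|t|^2-1)$, where $C$ is large and $0\leq\kappa\leq1$ vanishes near $0$ and equals $1$ near $1$. The usual formula for the Hessian of the energy, in which the integral is taken along the fibres, gives
\begin{equation}\label{eqn:hessian}
dd^cE(\Phi_t)=\frac1{n+1}\int_X(\omega+dd^c\Phi)^{n+1}=\frac{\varepsilon V}{n+1}\,dd^c|t|^2.
\end{equation}

Finally we recall Kiselman's principle [Kis78]. If $f(y,w)$ is psh on $\Omega\times\{\mathrm{Re}\,w<b\}$ and independent of $\mathrm{Im}\,w$, then $\inf_wf(\cdot,w)$ is psh on the domain $\Omega$ or identically $-\infty$.

\section{Construction of repelling functions}\label{sec:construction}

Until Corollary \ref{Cor:lower} we work with a K\"ahler form $\omega$ of volume $V$. We write $B(x,r)$ for its closed geodesic balls. Fix $0<v<V$ and put
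$$\gamma:=\Big(\frac vN\Big)^{\frac1n},\qquad c:=\frac n{n+1}\,\gamma.$$
We take $N$ so large that $c\leq1$. Constants written $C$ or $O(1)$ in this section may depend on $N$.

\subsection{The local model}

We first split a flat ball into $m^n$ equal isotropic poles. This is a potential-theoretic version of the full packing of a ball by $m^n$ equal balls [MP94]. See [CG09] and [Tru21] for the links between isotropic poles, K\"ahler packings and Seshadri constants.

\begin{Lem}\label{Lem:model} Let $0<s'<s$ and let $m\geq1$ be an integer. There are a psh function $f$ on $\{|z|^2<s\}\subset\C^n$ and $m^n$ distinct points $q$ with the following properties: $f=|z|^2$ near the boundary, $f$ is locally bounded away from the points $q$, and $f=\frac{s'}m\log|z-q|^2+O(1)$ near each $q$.
\end{Lem}

\pf Pick $s''\in(s',s)$. Let $h$ equal $|z|^2$ for $|z|^2\geq s''$ and $s''+s''\log(|z|^2/s'')$ elsewhere. It is convex and increasing in $\log|z|^2$, hence psh. Put
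$$f_a:=\frac{s'}m\log\sum_{l=1}^n|z_l^m-a^m|^2-C.$$
Choose $C$ such that $f_0<h$ on $\{s''\leq|z|^2\leq s\}$. Since $f_0=s'\log|z|^2+O(1)$ and $s'<s''$, we have $f_0>h$ on a small sphere $\{|z|=\eta\}$. Both inequalities persist for $f_a$ if $0<a<\eta/\sqrt n$ is small. Take $f=f_a$ on $\{|z|\leq\eta\}$ and $f=\max(f_a,h)$ elsewhere. The points $q$ are the common zeros of the $z_l^m-a^m$. \fin

\begin{Prop}\label{Prop:finite} For every large $N$ there are points $p_1,\dots,p_N\in X$ and a constant $C$ such that
$$\gamma^{-n}E(\varphi)\leq\sum_{i=1}^N\Big(\max_{B(p_i,r_i)}\varphi-c\log r_i^2\Big)+C$$
for all $\varphi\in\cH_-$ and all $r=(r_1,\dots,r_N)\in(0,1]^N$.
\end{Prop}

\pf Given $\varepsilon>0$, every point is the centre of a chart in which $dd^c|z|^2\leq\omega\leq(1+\varepsilon)dd^c|z|^2$. By Vitali's covering theorem, finitely many disjoint closed balls $\{|z|^2\leq s_j\}$ in such charts carry volume at least $(1-\varepsilon)V$. The form $(dd^c|z|^2)^n$ gives mass $s^n$ to $\{|z|^2\leq s\}$. So for $\varepsilon$ small we can fix $s_j'<s_j$ with $\sum_j(s_j')^n>v$. These choices do not depend on $N$.

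Let $m_j$ be the largest integer with $s_j'/m_j>\gamma$. As $N\to+\infty$ we have $\gamma^n\sum m_j^n\to\sum(s_j')^n>v=N\gamma^n$. Thus $\sum m_j^n\geq N$ for $N$ large. Apply Lemma \ref{Lem:model} in each ball. Let $g$ be $f-|z|^2$ in the balls and $0$ outside. Then $g$ is $\omega$-psh and has at least $N$ isotropic poles, all with coefficient $>\gamma$. Select $N$ of them, $p_1,\dots,p_N$.

On a small ball about $p_i$, take centred coordinates $w$ and a smooth potential $\rho_i$ of $\omega$. Replace $g$ there by $\max(g,\gamma\log|w|^2-\rho_i)$. If a large enough constant has been added to $\rho_i$, this does not change $g$ near the boundary of the ball. Remove the unselected poles in the same way, with $0$ in place of $\gamma$. After rescaling $w$ we obtain an $\omega$-psh function $g$, locally bounded away from the $p_i$, such that
$$g=\gamma\log|w|^2-\rho_i\quad\mbox{on disjoint balls }\{|w|<2\}\mbox{ about the }p_i.$$
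We may also assume that $\rho_i$ is bounded there and that $\{|w|\leq t\}\subset B(p_i,t)$ for $t\leq1$.

Let $g_r$ be the bounded $\omega$-psh function obtained by replacing $|w|$ with $\max(|w|,r_i)$ in the $i$-th ball. Then
$$\omega_{g_r}^n=\gamma^n\sum_i\sigma_i+\sigma_0.$$
Here $\sigma_i$ is a probability measure on $\{|w|=r_i\}$, while $\sigma_0$ lives outside the balls and does not depend on $r$. Let $g_{\bf1}$ correspond to $r=(1,\dots,1)$. The function $g_r-g_{\bf1}$ vanishes outside the balls $\{|w|<1\}$, and $\omega_{g_{\bf1}}=0$ inside them. So only one term survives in (\ref{eqn:cocycle}):
$$E(g_r)=E(g_{\bf1})+\frac{\gamma^{n+1}}{n+1}\sum_i\log r_i^2.$$
Since $\varphi\leq0$, (\ref{eqn:concave}) gives
$$E(\varphi)\leq E(g_r)+\int_X(\varphi-g_r)\,\omega_{g_r}^n\leq E(g_r)+\gamma^n\sum_i\Big(\max_{B(p_i,r_i)}\varphi-\gamma\log r_i^2\Big)+C.$$
The claim follows because $\gamma-\frac\gamma{n+1}=c$. \fin

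\subsection{A minimum principle on the space of K\"ahler potentials}

Proposition \ref{Prop:finite} leads us to consider, for $\varphi\in\cH$,
$$S\varphi(x):=\inf_{0<r\leq c}\Big(\max_{B(x,r)}\varphi-c\log r^2\Big).$$
Geodesic balls do not move holomorphically, so we modify $S$ slightly. We use Kiselman's attenuation of singularities in charts and glue by taking maxima, as in [Dem92] and [BK07]. The point to check is that no positivity is lost in the direction of a parameter.

\begin{Lem}\label{Lem:R} There is a constant $A$, depending only on $(X,\omega)$, with the following property. For every $c\in(0,1]$ there is a map $R$ from $\cH$ to upper semicontinuous functions on $X$ such that:

\noindent $(i)$ $|R\varphi-S\varphi|\leq Ac$ and $|R\varphi-R\psi|\leq\sup|\varphi-\psi|$;

\noindent $(ii)$ if $\Phi$ is smooth on $\D\times X$ and $\omega+dd^c\Phi>0$, then $(t,x)\mapsto R\Phi_t(x)$ is $(1+Ac)\omega$-psh on $\D\times X$.
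\end{Lem}

\pf Fix finitely many charts $z_a$, each defined near the closed ball $\{|z_a|\leq4\}$, such that the sets $\{|z_a|<1\}$ cover $X$. Let $\rho_a$ be a potential of $\omega$ in the $a$-th chart and let $B_a(x,r)$ denote closed Euclidean balls. On $U_a:=\{|z_a|<3\}$ put
$$R_a\varphi(x):=\inf_{0<r\leq c}\Big(\max_{B_a(x,r)}(\varphi+\rho_a)-c\log r^2\Big)-\rho_a(x).$$
There is $L\geq1$ such that, for $x\in U_a$ and $r\leq1$,
$$B(x,r/L)\subset B_a(x,r),\qquad B_a(x,r/L)\subset B(x,r),\qquad|\rho_a-\rho_a(x)|\leq Lr\ \mbox{ on }B_a(x,r).$$
Hence $|R_a\varphi-S\varphi|\leq A_0c$ on $U_a$, with $A_0:=L+2\log L$.

Choose smooth functions $0\leq\chi_a\leq1$, equal to $1$ on $\{|z_a|\leq1\}$ and supported in $\{|z_a|<2\}$. Set
$$R\varphi(x):=\max_{a\,:\,x\in U_a}\big(R_a\varphi(x)+3A_0c\,\chi_a(x)\big).$$
Then $(i)$ holds if $A\geq4A_0$. A term with $\chi_a(x)=0$ is at most $S\varphi(x)+A_0c$, while a term with $\chi_b(x)=1$ is at least $S\varphi(x)+2A_0c$. So near any point $x_0$ the maximum may be taken over the fixed set of indices $a$ with $x_0\in U_a$. In particular $R\varphi$ is upper semicontinuous.

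For $(ii)$, note that
$$(t,z,w)\longmapsto\max_{|\xi|\leq1}(\Phi_t+\rho_a)(z+e^w\xi)-2c\,\mathrm{Re}\,w$$
is continuous and psh on $\D\times U_a\times\{\mathrm{Re}\,w<\log c\}$, and does not depend on $\mathrm{Im}\,w$. By Kiselman's principle $R_a\Phi_t(x)+\rho_a(x)$ is psh in $(t,x)$. It remains to choose $A$ with $3A_0\,dd^c\chi_a\geq-A\omega$ for all $a$. \fin

For $x\in X^N$ we now define
\begin{equation}\label{eqn:W}
\Lambda(x,\varphi):=\sum_{i=1}^NR\varphi(x_i)-\gamma^{-n}E(\varphi),\qquad W(x):=\inf_{\varphi\in\cH_-}\Lambda(x,\varphi).
\end{equation}

\begin{Prop}\label{Prop:psh} For $N$ large, $W$ is a symmetric $(1+Ac)\,\omega_N$-psh function on $X^N$.
\end{Prop}

\pf The function $W$ is symmetric and upper semicontinuous. By Proposition \ref{Prop:finite} and Lemma \ref{Lem:R}$(i)$, it is finite at $(p_1,\dots,p_N)$.

Let $\rho$ be a potential of $(1+Ac)\omega_N$ in a chart of $X^N$, and let $t\mapsto x(t)$, $t\in\overline\D$, be an affine disc in that chart. Let $h$ be continuous on $\partial\D$ with $h(t)>(W+\rho)(x(t))$. Writing $dt$ for normalised arc length, we have to show that
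\begin{equation}\label{eqn:submean}
(W+\rho)(x(0))\leq\int_{\partial\D}h\,dt.
\end{equation}

By upper semicontinuity, $\partial\D$ is covered by finitely many open arcs $J_j$, each with some $\varphi^j\in\cH_-$ such that $\Lambda(x(t),\varphi^j)+\rho(x(t))<h(t)$ on $J_j$. Given $\eta>0$, choose a smooth partition of unity $(\kappa_j)$ subordinate to $(J_j)$ that takes only the values $0$ and $1$ outside a set of measure $<\eta$. Put $\varphi_t:=\sum_j\kappa_j(t)\varphi^j\in\cH_-$. These functions are bounded independently of $t$ and $\eta$, hence so is $\Lambda(x(t),\varphi_t)$. Thus
\begin{equation}\label{eqn:boundary}
\int_{\partial\D}\big(\Lambda(x(t),\varphi_t)+\rho(x(t))\big)\,dt\leq\int_{\partial\D}h\,dt+C\eta
\end{equation}
with $C$ independent of $\eta$.

Let $\Phi$ solve (\ref{eqn:dirichlet}) with these boundary values. It is subharmonic in $t$, so $\Phi_t\in\cH_-$ for all $t$. Put $\varepsilon':=\varepsilon V\gamma^{-n}/(n+1)$. By Lemma \ref{Lem:R} and (\ref{eqn:hessian}), the function
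$$t\longmapsto\Lambda(x(t),\Phi_t)+\rho(x(t))+\varepsilon'|t|^2$$
is subharmonic on $\D$ and upper semicontinuous on $\overline\D$. Its value at $0$ is at least $(W+\rho)(x(0))$. By (\ref{eqn:boundary}), its mean over $\partial\D$ is at most $\int h\,dt+C\eta+\varepsilon'$. Letting $\varepsilon\to0$ and then $\eta\to0$ gives (\ref{eqn:submean}). \fin

\subsection{Singularities along the diagonals}

Each function $\Lambda(\cdot,\varphi)$ is bounded. The poles of $W$ are created by the infimum: $M$ nearby points all gain from the same well of $\varphi$, whose energy is paid only once.

\begin{Prop}\label{Prop:poles} We have $\nu(W,\Delta_I)\geq\gamma\,\ell(|I|)$ for every $I$.
\end{Prop}

\pf Let $M:=|I|\geq2$ and $s:=\gamma M^{1/n}$. Fix $p\in X$. Take coordinates $z$ centred at $p$, a local potential $\rho$ of $\omega$, and a cut-off function $0\leq\chi\leq1$ supported in the chart and equal to $1$ on an open neighbourhood $U$ of $p$. For $\tau\geq0$ put
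$$u_\tau:=\chi\cdot\big(s\log(|z|^2+e^{-\tau})-\rho\big)-C,$$
where $C$ is chosen so that $u_\tau\leq-1$ for all $\tau$. By Lemma \ref{Lem:diff} and (\ref{eqn:DT}),
$$\frac d{d\tau}E(P_Xu_\tau)=-s\int_{\{P_Xu_\tau=u_\tau\}}\frac{\chi\,e^{-\tau}}{|z|^2+e^{-\tau}}\;\omega_{u_\tau}^n.$$
On the contact set $\omega_{u_\tau}^n$ is a positive measure of mass $V$, so the part of the integral outside $U$ is $O(e^{-\tau})$. On $U$ we have $\omega_{u_\tau}=s\,dd^c\log(|z|^2+e^{-\tau})$. After rescaling $z$, the part of the integral inside $U$ is therefore at most
$$s^n\int_{\C^n}\frac{\big(dd^c\log(1+|z|^2)\big)^n}{1+|z|^2}=\frac{s^n}{n+1}.$$
Integrating in $\tau$ and writing $r^2=e^{-\tau}$, we get $E(P_Xu_\tau)\geq\frac{s^{n+1}}{n+1}\log r^2-O(1)$.

By regularisation and Dini's lemma there is $\varphi\in\cH$ with $P_Xu_\tau\leq\varphi\leq u_\tau+1$. Thus $\varphi\in\cH_-$ and, for $r$ small,
$$E(\varphi)\geq\frac{s^{n+1}}{n+1}\log r^2-O(1),\qquad\varphi\leq s\log r^2+O(1)\ \mbox{ on }B(p,2r).$$
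Let $y\in X^N$ satisfy $y_i\in B(p,r)$ for all $i\in I$. Then $S\varphi(y_i)\leq(s-c)\log r^2+O(1)$ for $i\in I$, and $S\varphi(y_i)\leq O(1)$ for the other indices. Hence
$$W(y)\leq\Big(M(s-c)-\frac{s^{n+1}}{(n+1)\gamma^n}\Big)\log r^2+O(1)=\gamma\,\ell(M)\log r^2+O(1).$$
This is the required bound at every point of $\Delta_I$ lying over $p$. \fin

\begin{Cor}\label{Cor:lower} If $\alpha$ is big, then $\liminf N\gamma_N(\alpha)^n\geq\vol(\alpha)$.
\end{Cor}

\pf Let $0<v<\vol(\alpha)$ and take $\pi$, $\widetilde\omega$, $Z$ as in (\ref{eqn:fujita}). Write $\pi^\star\theta+dd^c\psi=\widetilde\omega+[Z]$ with $\psi$ quasi-psh. Let $W$ be the function (\ref{eqn:W}) for $(\widetilde X,\widetilde\omega)$ and $v$. Then
$$\frac{W(x)}{1+Ac}+\sum_i\psi(x_i)$$
is $(\pi^\star\theta)_N$-psh on $\widetilde X^N$. So it descends to a symmetric $\theta_N$-psh function $\Psi$ on $X^N$.

Let $X_0\subset X$ be a dense open set over which $\pi$ is an isomorphism. By Proposition \ref{Prop:poles}, the Lelong numbers of $\Psi$ on $\Delta_I\cap X_0^N$ are at least $\gamma\,\ell(|I|)/(1+Ac)$. By semicontinuity the same holds on all of $\Delta_I$. Hence $N\gamma_N(\alpha)^n\geq v/(1+Ac)^n$. Now $A$ does not depend on $N$ and $c\to0$. \fin

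\section{The exclusion principle and Fekete points}\label{sec:exclusion}

In this section $\alpha$ is big. Only collisions of a positive proportion of the points will matter, so we isolate the following property.

\begin{Def}\label{Def:exclusive} Let $v>0$. Let $\Psi_N$ be symmetric $\theta_N$-psh functions with $\sup\Psi_N=0$, where $N$ runs through an infinite set of integers. The sequence is called $v$-{\bf exclusive} if there are $\varepsilon_N\to0$ such that
$$\frac1N\,\nu(\Psi_N,\Delta_I)\geq\frac n{n+1}\,v^{\frac1n}\Big(\frac{|I|}N\Big)^{1+\frac1n}-\varepsilon_N\qquad\mbox{for all }I.$$
\end{Def}

If $\Psi_N\in\cS_N(\theta,\gamma_N)$ and $\liminf N\gamma_N^n\geq v$, then $(\Psi_N)$ is $v$-exclusive by the definition of $\ell$.

\begin{Rem}\label{Rem:slater} {\rm The functions (\ref{eqn:slater}) are $\vol(\alpha)$-exclusive. Indeed, list the monomials in $n$ variables by increasing degree. The $j$-th one has degree $d_j\geq(n!\,j)^{1/n}-n$, since $j\leq\binom{d_j+n}{n}$. A holomorphic function that is alternating in $M$ points vanishes, where these points coincide, to order at least
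$$d_1+\dots+d_M\geq\frac n{n+1}(n!)^{\frac1n}M^{1+\frac1n}-nM.$$
Divide by $kN$ and use $n!\,N/k^n\to\vol(\alpha)$. So the results below contain the case of line bundles.}
\end{Rem}

\begin{Prop}\label{Prop:exclusion} Let $(\Psi_N)$ be $v$-exclusive and let $u$ be smooth. Let $x^N$ be Fekete configurations of $(X,u)$. Then every weak limit point $\mu$ of $\delta(x^N)$ satisfies
$$v\,\mu\leq\vol(\alpha)\,\mu_{X,u}.$$
In particular $v\leq\vol(\alpha)$. If $v=\vol(\alpha)$, then $\delta(x^N)\to\mu_{X,u}$.
\end{Prop}

\pf Write $x=x^N$ and $G(y):=\Psi_N(y)-\sum_iu(y_i)$. This function is $(\theta_u)_N$-psh and attains its finite maximum at $x$.

We first locate the support of $\mu$. Freeze all variables but the $i$-th. The function $G-G(x)+u$ of the remaining variable is $\theta$-psh, lies below $u$ and equals $u$ at $x_i$. So each $x_i$ belongs to the closed set $D:=\{P_Xu=u\}$, and $\mu$ is carried by $D$. At a point of $D$, $u$ touches a $\theta$-psh function from above, so $\theta_u\geq0$ there.

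Next we bound second moments from below. Let $p\in X$ and let $H$ be a positive definite $(1,1)$-form at $p$ with $H>\theta_u(p)$. Choose coordinates $z$ centred at $p$ with $dd^c|z|^2=H$ at $p$. Choose $s_0>0$ with $\theta_u\leq dd^c|z|^2$ on $\{|z|^2<4s_0\}$. For $s\leq s_0$ put
$$B_s:=\{|z|^2<s\},\qquad I:=\{i\,;\,x_i\in B_s\},\qquad Q:=\sum_{i\in I}|z(x_i)|^2.$$
For $\lambda\in\C$ with $|\lambda|<2$, let $x(\lambda)$ be obtained from $x$ by multiplying $z(x_i)$ by $\lambda$ for each $i\in I$. The function $G(x(\lambda))+Q|\lambda|^2$ is subharmonic and finite at $\lambda=1$. Since $x(0)\in\Delta_I$, its Lelong number at $0$ is at least $\nu:=\nu(\Psi_N,\Delta_I)$. It therefore stays subharmonic after subtracting $\nu\log|\lambda|^2$. Apply the maximum principle on $\{|\lambda|\leq t\}$, $1<t<2$, and use $G\leq G(x)$:
$$G(x)+Q\leq G(x)+Qt^2-\nu\log t^2.$$
Letting $t\to1$ gives $\nu\leq Q$. We divide by $N$ and pass to the limit:
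\begin{equation}\label{eqn:moment}
\frac n{n+1}\,v^{\frac1n}\,\mu(B_s)^{1+\frac1n}\leq\int_{B_s}|z|^2\,d\mu.
\end{equation}
This holds when $\mu(\partial B_s)=0$, hence for all $s\leq s_0$ by left continuity.

Finally we read off the density. The right-hand side of (\ref{eqn:moment}) is at most $s\,\mu(B_s)$, so $\mu(B_s)=O(s^n)$. Thus $\mu$ has finite upper density at every point of $X$ and is absolutely continuous. Let $p\in D$ be a Lebesgue point of its density, and write $\mu=aH^n$ at $p$. Then
$$\mu(B_s)=as^n+o(s^n),\qquad\int_{B_s}|z|^2\,d\mu=\frac n{n+1}\,as^{n+1}+o(s^{n+1}).$$
So (\ref{eqn:moment}) gives $va\leq1$, that is, $v\mu\leq H^n$ at $p$. Letting $H$ decrease to $\theta_u(p)$ we obtain $v\mu\leq{\bf1}_D\,\theta_u^n$. By (\ref{eqn:DT}), this is the stated inequality. The last two assertions follow because $\mu$ and $\mu_{X,u}$ both have mass one. \fin

\noindent{\it End of proof of Theorem \ref{The:vol}.} Let $\alpha$ be big and $0<v<\limsup N\gamma_N(\alpha)^n$. A subsequence of $(\Psi_N^\theta)$ is $v$-exclusive, so $v\leq\vol(\alpha)$ by Proposition \ref{Prop:exclusion}. Together with Corollary \ref{Cor:lower}, this proves the theorem for big classes. If $\alpha$ is pseudoeffective but not big, pick a K\"ahler form $\omega$. Then $\gamma_N(\alpha)\leq\gamma_N(\alpha+\varepsilon\{\omega\})$, and $\vol(\alpha+\varepsilon\{\omega\})\to0$ as $\varepsilon\to0$. \fin

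In particular $(\Psi_N^\theta)$ is $\vol(\alpha)$-exclusive when $\alpha$ is big. Theorem \ref{The:introFekete} is thus a special case of the following statement.

\begin{The}\label{The:Fekete} Let $(\Psi_N)$ be $\vol(\alpha)$-exclusive. Let $K$ be compact and non-pluripolar and let $u\in C^0(X)$.

\noindent $(a)$ We have $F_N(K,u)\to-\cE(P_Ku)$.

\noindent $(b)$ If $x^N\in K^N$ and $\frac1N\big(\Psi_N(x^N)-\sum_iu(x_i^N)\big)\geq F_N(K,u)-o(1)$, then $\delta(x^N)\to\mu_{K,u}$.
\end{The}

\pf Suppose first that $K=X$ and that $u$ is smooth. The functions $f_N(t):=F_N(X,tu)$ are convex and uniformly Lipschitz, and $f_N(0)=0$. Outside a countable set of values of $t$ they are all differentiable. There $f_N'(t)=-\int u\,d\delta(x)$ for any Fekete configuration $x$ of $(X,tu)$. By Proposition \ref{Prop:exclusion}, dominated convergence and Lemma \ref{Lem:diff},
$$F_N(X,u)\longrightarrow-\int_0^1\!\!\int_Xu\,d\mu_{X,tu}\,dt=-\cE(P_Xu).$$
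Both sides are $1$-Lipschitz in $u$ for the sup norm, so this extends to continuous $u$.

Now let $K$ be arbitrary. With $u_j$ and $\chi$ as in Lemma \ref{Lem:diff}$(i)$, we have $F_N(K,u)\leq F_N(X,u_j+j\chi)$. Letting $N$ and then $j$ tend to infinity gives $\limsup F_N(K,u)\leq-\cE(P_Ku)$.

Conversely, let continuous functions $w_j$ decrease to $P_Ku$. By the definition of $P_Ku$, every $\theta$-psh function $\psi$ satisfies $\sup_X(\psi-w_j)\leq\sup_K(\psi-u)$. Applying this to one variable at a time, we get $F_N(X,w_j)\leq F_N(K,u)$. Since $P_Xw_j$ decreases to $P_Ku$, it follows that $\liminf F_N(K,u)\geq-\cE(P_Ku)$. This proves $(a)$.

Part $(b)$ follows by the variational argument of [BBW11]. Let $\mu$ be a limit point of $\delta(x^N)$, let $w\in C^0(X)$ and $t\in\R$. Use $x^N$ as a competitor in the definition of $F_N(K,u+tw)$. By $(a)$ we obtain
$$\cE(P_K(u+tw))\leq\cE(P_Ku)+t\int w\,d\mu.$$
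Lemma \ref{Lem:diff}$(ii)$ then gives $\int w\,d\mu=\int w\,d\mu_{K,u}$. \fin

\section{Calabi--Yau metrics as limits}\label{sec:random}

Here $\theta=\omega$ is a K\"ahler form of volume $V$, and $\mu$ is a smooth positive volume form of mass one.

\begin{The}\label{The:random} The conclusions of Theorem \ref{The:introRandom} hold for every $V$-exclusive sequence $(\Psi_N)$.
\end{The}

Let $\Delta$ be the trace of $dd^c$ with respect to the K\"ahler metric $\omega+dd^c\varphi_0$, whose volume form is proportional to $\mu$. Let $q_t(x,y)$ be the kernel of $e^{t\Delta}$ with respect to $\mu$. It is smooth, positive and symmetric. Let $Q_t$ denote the operator on $X^N$ that applies $e^{t\Delta}$ in each variable.

\begin{Lem}\label{Lem:heat} There are constants $C_0$ and $L_t$, independent of $N$, with the following property. For every $\omega_N$-psh function $\Psi$, we have $Q_t\Psi\geq\Psi-C_0Nt$, and $Q_t\Psi$ is $L_t$-Lipschitz in each variable.
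\end{Lem}

\pf The Laplacian of $\Psi$ in each variable is at least $-C_0$, where $C_0$ bounds the trace of $\omega$. This gives the first claim for smooth $\Psi$, and in general by decreasing approximation. As a function of one variable, $Q_t\Psi$ equals $e^{t\Delta}\psi$ for some $\omega$-psh function $\psi$ on $X$. The second claim follows because $\psi-\sup\psi$ lies in a fixed bounded subset of $L^1(X)$ and $q_t$ is smooth. \fin

\noindent{\it Proof of Theorem \ref{The:random}, part $(a)$.} Replace $\omega$ by $\omega+dd^c\varphi_0$, and replace $\Psi_N$ by $\Psi_N-\sum_i\varphi_0(x_i)$ minus its supremum. The sequence remains $V$-exclusive and $\varphi_N$ becomes $\varphi_N-\varphi_0$. So we may assume that $\mu=\omega^n/V$, and we must show that $\varphi_N\to0$.

We first prove that
\begin{equation}\label{eqn:mean}
\frac1N\int\Psi_N\,d\mu^{\otimes N}\longrightarrow0.
\end{equation}
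Choose $x^N$ with $\Psi_N(x^N)=0$. By Proposition \ref{Prop:exclusion} with $u=0$, we have $\delta(x^N)\to\mu$. Let $d_1$ be the $L^1$-Wasserstein distance, which metrises weak convergence. The distance $d_1(\delta(x),\delta(y))$ is the minimum over permutations $\pi$ of $\frac1N\sum_id(x_i,y_{\pi(i)})$. Since $Q_t\Psi_N$ is symmetric, Lemma \ref{Lem:heat} gives
$$\frac1N\,Q_t\Psi_N(y)\geq-C_0t-L_t\,d_1\big(\delta(x^N),\delta(y)\big),\qquad y\in X^N.$$
Integrate this against $\mu^{\otimes N}$, which is invariant under $Q_t$. The integral of the last term tends to $0$ by the law of large numbers. As $t>0$ is arbitrary and $\Psi_N\leq0$, we get (\ref{eqn:mean}).

We now vary $\mu$ by complex dilations. Fix $p\in X$ and a chart $\{|z|<2\}$ centred at $p$ on which $\omega\leq C\,dd^c|z|^2$. Let $\sigma\leq\mu$ be a positive measure with smooth radial density and compact support in $\{|z|<1\}$. For $|\lambda|<2$, let $\sigma_\lambda$ be its image under $z\mapsto\lambda z$ and put
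$$G_N(\lambda):=\frac1N\int\Psi_N\,d(\mu-\sigma+\sigma_\lambda)^{\otimes N}\leq0.$$
Expanding the tensor power shows that $NG_N$ is an average of functions $\lambda\mapsto\Psi_N(x(\lambda))$. In each of these, some of the points lying in $\{|z|<1\}$ are multiplied by $\lambda$ and the others are fixed. Hence $G_N(\lambda)+C|\lambda|^2$ is subharmonic. It depends only on $|\lambda|$, so $s\mapsto G_N(e^s)+Ce^{2s}$ is convex for $s<\log2$.

Put $\dot\sigma:=\frac d{ds}\big|_{s=0}\sigma_{e^s}$. This is a smooth signed measure of mass zero. By the symmetry of $\Psi_N$, the derivative of $G_N(e^s)$ at $s=0$ equals $\int\varphi_N\,d\dot\sigma$. Convexity and $G_N\leq0$ now give
$$s\int\varphi_N\,d\dot\sigma\leq-G_N(1)+C(e^{2s}-1-2s),\qquad|s|<\log2.$$
By (\ref{eqn:mean}), $G_N(1)\to0$. Taking small $s$ of both signs, we conclude that $\int\varphi_N\,d\dot\sigma\to0$.

The $\varphi_N$ are $\omega$-psh with mean zero, so they form a relatively compact subset of $L^1(X)$. Let $\psi$ be an $\omega$-psh limit point. Then $\int\psi\,d\dot\sigma=0$. By linearity this also holds without the restriction $\sigma\leq\mu$. Applying it to the measures $\sigma_{e^s}$, we see that $\int\psi\,d\sigma_{e^s}$ is constant for $s\leq0$. Since $\psi$ is quasi-psh, letting $s\to-\infty$ yields
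$$\int\psi\,d\sigma=\sigma(X)\,\psi(p).$$
If $\psi$ attains its maximum at $p$, it is therefore constant near $p$. So the set where the maximum is attained is open and closed, and $\psi$ is constant. Its mean is zero, hence $\psi=0$. \fin

\noindent{\it Proof of Theorem \ref{The:random}, part $(b)$.} We use the following consequence of [Ber17, Theorem 1.1]. Let $H_N$ be symmetric lower semicontinuous functions on $X^N$ whose Laplacians in the first variable are uniformly bounded above. Suppose that, for some sequence $\beta_N\to+\infty$ and every $u\in C^0(X)$,
$$-\frac1{N\beta_N}\log\int e^{-\beta_N(H_N(x)+\sum_iu(x_i))}\,d\mu^{\otimes N}(x)\longrightarrow{\cal F}(u),$$
where ${\cal F}$ is G\^ateaux differentiable on $C^0(X)$. Suppose also that some $u\in C^0(X)$ satisfies $d{\cal F}_u=e^{\beta u}\mu/\int e^{\beta u}d\mu$. Then, under the probability measures proportional to $e^{-\beta H_N}\mu^{\otimes N}$, the empirical measures converge in probability to $d{\cal F}_u$.

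Take $H_N=-\Psi_N$, which satisfies the Laplacian bound, and any $\beta_N\to+\infty$. Fix $u\in C^0(X)$ and let $x$ maximise $G:=\Psi_N-\sum_iu(x_i)$. By Lemma \ref{Lem:heat},
$$Q_tG(x)\geq G(x)-N\varepsilon(t),\qquad\varepsilon(t):=C_0t+\sup|e^{t\Delta}u-u|.$$
Jensen's inequality gives $e^{\beta_NQ_tG(x)}\leq(\sup q_t)^N\int e^{\beta_NG}d\mu^{\otimes N}$. Hence
$$F_N(X,u)-\varepsilon(t)-\frac{\log\sup q_t}{\beta_N}\leq\frac1{N\beta_N}\log\int e^{\beta_NG}\,d\mu^{\otimes N}\leq F_N(X,u).$$
Let $N\to+\infty$ and then $t\to0$. By Theorem \ref{The:Fekete}, the required limit exists and ${\cal F}(u)=\cE(P_Xu)$. By Lemma \ref{Lem:diff}, ${\cal F}$ is G\^ateaux differentiable with $d{\cal F}_u=\mu_{X,u}$. For $u=\varphi_\beta$ we have $P_Xu=u$, so $\mu_{X,u}$ is the probability measure $e^{\beta\varphi_\beta}\mu$. This proves Theorem \ref{The:random}, and with it Theorem \ref{The:introRandom}. \fin

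\vspace{2ex}

\noindent{\bf References.}

{\setlength{\parindent}{0pt}\setlength{\parskip}{1ex}

[Aub78] T. Aubin --- {\it \'Equations du type Monge-Amp\`ere sur les vari\'et\'es k\"ahl\'eriennes compactes} --- Bull. Sci. Math. {\bf 102} (1978), 63--95.

[Ber17] R. J. Berman --- {\it Large Deviations for Gibbs Measures with Singular Hamiltonians and Emergence of K\"ahler-Einstein Metrics} --- Comm. Math. Phys. {\bf 354} (2017), 1133--1172.

[Ber19] R. J. Berman --- {\it From Monge-Amp\`ere Equations to Envelopes and Geodesic Rays in the Zero Temperature Limit} --- Math. Z. {\bf 291} (2019), 365--394.

[BB10] R. J. Berman, S. Boucksom --- {\it Growth of Balls of Holomorphic Sections and Energy at Equilibrium} --- Invent. Math. {\bf 181} (2010), 337--394.

[BBGZ13] R. J. Berman, S. Boucksom, V. Guedj, A. Zeriahi --- {\it A Variational Approach to Complex Monge-Amp\`ere Equations} --- Publ. Math. IH\'ES {\bf 117} (2013), 179--245.

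[BBW11] R. J. Berman, S. Boucksom, D. Witt Nystr\"om --- {\it Fekete Points and Convergence towards Equilibrium Measures on Complex Manifolds} --- Acta Math. {\bf 207} (2011), 1--27.

[BK07] Z. B\l ocki, S. Ko\l odziej --- {\it On Regularization of Plurisubharmonic Functions on Manifolds} --- Proc. Amer. Math. Soc. {\bf 135} (2007), 2089--2093.

[Bou02] S. Boucksom --- {\it On the Volume of a Line Bundle} --- Internat. J. Math. {\bf 13} (2002), 1043--1063.

[Bou12] S. Boucksom --- {\it Monge-Amp\`ere Equations on Complex Manifolds with Boundary} --- Lecture Notes in Math. {\bf 2038}, Springer (2012), 257--282.

[BEGZ10] S. Boucksom, P. Eyssidieux, V. Guedj, A. Zeriahi --- {\it Monge-Amp\`ere Equations in Big Cohomology Classes} --- Acta Math. {\bf 205} (2010), 199--262.

[Che00] X. X. Chen --- {\it The Space of K\"ahler Metrics} --- J. Diff. Geom. {\bf 56} (2000), 189--234.

[CG09] D. Coman, V. Guedj --- {\it Quasiplurisubharmonic Green Functions} --- J. Math. Pures Appl. {\bf 92} (2009), 456--475.

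[DX24] T. Darvas, M. Xia --- {\it The Volume of Pseudoeffective Line Bundles and Partial Equilibrium} --- Geom. Topol. {\bf 28} (2024), 1957--1993.

[Dem92] J.-P. Demailly --- {\it Regularization of Closed Positive Currents and Intersection Theory} --- J. Alg. Geom. {\bf 1} (1992), 361--409.

[DT21] E. Di Nezza, S. Trapani --- {\it Monge-Amp\`ere Measures on Contact Sets} --- Math. Res. Lett. {\bf 28} (2021), 1337--1352.

[GZ17] V. Guedj, A. Zeriahi --- {\it Degenerate Complex Monge-Amp\`ere Equations} --- EMS Tracts in Mathematics {\bf 26} (2017).

[Kis78] C. O. Kiselman --- {\it The Partial Legendre Transformation for Plurisubharmonic Functions} --- Invent. Math. {\bf 49} (1978), 137--148.

[LRY19] E. H. Lieb, N. Rougerie, J. Yngvason --- {\it Local Incompressibility Estimates for the Laughlin Phase} --- Comm. Math. Phys. {\bf 365} (2019), 431--470.

[MP94] D. McDuff, L. Polterovich --- {\it Symplectic Packings and Algebraic Geometry} --- Invent. Math. {\bf 115} (1994), 405--429.

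[Tos26] V. Tosatti --- {\it Transcendental Morse Inequality on K\"ahler Manifolds} --- arXiv:2608.30153.

[Tru21] A. Trusiani --- {\it Multipoint Okounkov Bodies} --- Ann. Inst. Fourier {\bf 71} (2021), 2595--2646.

[Yau78] S.-T. Yau --- {\it On the Ricci Curvature of a Compact K\"ahler Manifold and the Complex Monge-Amp\`ere Equation, I} --- Comm. Pure Appl. Math. {\bf 31} (1978), 339--411.

}

\end{document}
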